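# Computational complexity of finding integer points near a curve: the Table Maker's Dilemma without heuristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of finding all integer points within distance $\delta$ of the curve $Y=Nf(X/N)$. For $N=2^p$ and $\delta=2^{-m}$, this is the search for the hard-to-round cases of $f$ in precision $p$, known as the Table Maker's Dilemma. The fastest known methods use lattice reduction, and their running time rests on the unproved assumption that two auxiliary polynomials have no common factor.

We give deterministic algorithms which need no such assumption. In the central case $m=p$ the running time is $2^{p/2+O(\sqrt p)}$, for every polynomial-time computable $C^4$ function with nonvanishing second derivative. For transcendental analytic functions and $m=(s-1)p$, with $s\ge2$ an integer, it is $O(2^{p/s+\varepsilon p})$ away from finitely many points. No point has to be excluded for exponentials and logarithms. The analysis also shows that the dilate by $N$ of an arc with nonvanishing curvature contains $O(N^{1/2}\log^4N)$ integer points if the arc is $C^4$, and $O(N^{4/7}\log^4N)$ if it is $C^3$.

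## 1. Introduction

This paper is about the time needed to find the set
$$
S(N,\delta)=\{(X,Y)\in\mathbb Z^2:\ 0\le X\le N,\ |Y-Nf(X/N)|\le\delta\}. \tag{1}
$$
The function $f:[0,1]\to\mathbb R$ is fixed, and the integer $N$ and the tolerance $\delta$ are the inputs. Real numbers cannot be compared exactly, so we say that an algorithm *lists* $S(N,\delta)$ if its output contains $S(N,\delta)$ and is contained in $S(N,2\delta)$.

### 1.1. Why integer points near a curve?

To round $f(x)$ correctly to $p$ bits, a mathematical library must decide on which side of a rounding boundary this value lies. The working precision that it needs depends on the inputs whose values come closest to a boundary. After scaling, the inputs which need about $m$ extra bits or more form the set $S(2^p,2^{-m})$. For rounding to nearest, $f$ is replaced by $2f$.

If the values of $f$ behaved randomly, this set would have about $2^{p-m}$ elements. The worst cases are therefore expected near $m=p$, and exhaustive search needs $2^p$ evaluations to find them.

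### 1.2. A note on the independence assumption

The lattice methods of [17, 16, 2] cut the curve into short arcs. For each arc they compute two integer polynomials of absolute value less than $1$ near the arc. Both vanish at the points of (1), which can then be recovered from a resultant. If the resultant is never identically zero, the total cost is about $2^{p^2/(p+m)}$ [16].

One might expect this assumption to hold whenever $f$ is transcendental, but it does not.

**Example 1 (A curve close to a parabola).** Let $f(x)=x^2+x^{100}\exp(x)$, $N=M^2$ and $\delta=N^{-2}$. The predicted cost is about $N^{1/3}$. However, $S(N,\delta)$ contains $(Mj,j^2)$ for all integers $0\le j\le\frac12N^{0.47}$, so the output alone is larger than that.

### 1.3. Contributions

Our main results are Theorems 12 and 15. They give the following.

- If $f$ is $C^4$ and $f''$ has no zero, then $S(N,1/N)$ can be listed in deterministic time $N^{1/2}2^{O(\sqrt{\log N})}$.
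- More generally, the time is $N^{3/4}\delta^{1/4}2^{O(\sqrt{\log N})}$ for $N^{-1}\le\delta\le N^{-3/5}$. Three derivatives suffice when $\delta\ge N^{-5/7}$.
- In the same ranges, $S(N,\delta)$ has $O(N^{3/4}\delta^{1/4}\log^4N)$ elements.
- If $f$ is analytic and transcendental and $s\ge2$ is an integer, then $S(N,N^{1-s})$ can be listed in time $O(N^{1/s+\varepsilon})$ over any closed subinterval avoiding a certain finite set. Example 1 shows that such a set is needed. It is empty for exponentials and logarithms.

The exponent $1/2$ is optimal for the class of functions in the first item, both for listing and for counting. Indeed, $f(x)=x^2$ gives more than $\sqrt N$ points when $N$ is a square.

The idea is to prescribe the leading terms of the auxiliary polynomials. One has leading term $aX^i$ and the other has leading term $bY^j$, so they cannot share a factor. We first build a basis of polynomials adapted to the arc. Lattice reduction is then used only to control the coordinates of low degree in this basis.

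### 1.4. Related work

Lefèvre's method [12] uses linear approximations and costs about $2^{2p/3}$. Elkies [6] applied linear approximation and lattice reduction to rational points near curves. Stehlé, Lefèvre and Zimmermann [17] brought in Coppersmith's method [4], and Stehlé [16] obtained the heuristic cost quoted in Section 1.2. Brisebarre and Hanrot [2] use Chebyshev nodes and obtain large practical gains, but their analysis is still heuristic. We know of no published unconditional bound with exponent below $2/3$ for $m=p$. Our algorithms attain the exponents $1/2$ and $1/s$ that these heuristics predict. They do not lower them.

The counting problem is older. For the dilate by $N$ of a strictly convex arc, Jarník [10] proved the exponent $2/3$. Swinnerton-Dyer [18] obtained $3/5+\varepsilon$ for $C^3$ arcs, and Schmidt [15] gave a uniform version. The expected exponent is $1/2+\varepsilon$. Bombieri and Pila [1] proved it for $C^\infty$ arcs, and Pila [14] treated arcs with a large finite number of derivatives under a nondegeneracy condition. For points near a curve, see [9]. To our knowledge the exponents $1/2$ for $C^4$ arcs and $4/7$ for $C^3$ arcs are new.

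Several of our tools are classical. The rounding in Lemma 5 is a two-variable form of a device used by Fekete and Szegő [8], and Theorem 7 is in the spirit of Fekete's finiteness theorem [7]. Chinburg, Hemenway, Heninger and Scherr [3] connected these ideas to Coppersmith's method. Sorting arcs by rational approximations to their slope is standard [9]. Lemma 13 uses the differentiation argument of Ein and Lazarsfeld [5] and Xu [19]. Like Nagata's theorem for a square number of points [13], it gives a sharp bound because certain parameters are integers.

## 2. Preliminaries

### 2.1. Notations and basic facts

Logarithms are in base $2$. Given positive integers $s,t$, we use the weighted degree
$$\deg X^iY^j=si+tj,$$
with $\deg0=-\infty$. There are at most $n+1$ monomials of degree $n$. We write $P=\mu+\cdots$ to mean that $\deg(P-\mu)<\deg\mu$.

**Lemma 2 (Elimination).** *Let $P_1=aX^i+\cdots$ and $P_2=bY^j+\cdots$ be integer polynomials, with $a,b\ne0$ and $i,j\ge1$. They have at most $ij$ common zeros in $\mathbb C^2$. Their common integer zeros can be found in time polynomial in their degrees and bit sizes.*

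*Proof.* Modulo $(P_1,P_2)$, a monomial divisible by $X^i$ or $Y^j$ is congruent to a polynomial of smaller degree. Hence $\mathbb C[X,Y]/(P_1,P_2)$ has dimension at most $ij$, which bounds the number of zeros.

The leading coefficient of $P_2$ in $Y$ is constant. So the resultant with respect to $Y$ vanishes exactly at the abscissae of the common zeros, and in particular it is nonzero. We find its integer roots, substitute each of them in $P_2$, and find the integer roots in $Y$. This takes polynomial time [11]. ∎

### 2.2. Complexity model

We count bit operations of deterministic algorithms. In statements about running time, $f$ is assumed to be *polynomial-time computable*. This means that for rational $x$, the value $f(x)$ can be approximated within $2^{-n}$ in time polynomial in $n$ and the size of $x$. If $f$ is $C^r$, finite differences show that its derivatives of order less than $r$ are polynomial-time computable too. The counting statements need no computability assumption.

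Tolerances given to an algorithm are rationals with $O(\log N)$ bits. Constants which depend only on $f$ and other fixed parameters may be built into the algorithm. We assume throughout that $N$ is large, since bounded instances can be treated by exhaustive search.

To list $S(N,\delta)$, it is enough to produce a set of *candidates* containing it. For each candidate with $0\le X\le N$, we compute $|Y-Nf(X/N)|$ within $\delta/2$, and we keep the candidate if the result is at most $3\delta/2$.

### 2.3. Short vectors

**Theorem 3 (Minkowski; Lenstra, Lenstra and Lovász [11]).** *A full-rank lattice in $\mathbb R^n$ with determinant $\Delta$ contains a nonzero vector of maximum norm at most $\Delta^{1/n}$. Given a rational basis, one can find in polynomial time a nonzero lattice vector of Euclidean norm at most $2^{(n-1)/4}\Delta^{1/n}$.*

## 3. The generic auxiliary polynomial method

In this section $S\subset\mathbb Z^2$ is an unknown set, and the weights $s,t$ are fixed. All that we know about $S$ is that certain polynomials are small on it. Sections 4 and 5 explain how to obtain these polynomials.

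**Definition 4 (Small basis).** Let $g\ge8$ and $k\ge1$ be integers. A *$(g,k)$-basis for $S$* is a family of polynomials $B_\mu\in\mathbb Q[X,Y]$, indexed by the monomials $\mu$, such that
$$
B_\mu=\mu+\cdots\qquad\text{and}\qquad |B_\mu(z)|\le2^{g(k-\deg\mu)}\quad\text{for all }z\in S. \tag{2}
$$

Such a family is a basis of $\mathbb Q[X,Y]$. We write $P=\sum_\mu[P]_\mu B_\mu$. The coordinate $[P]_\mu$ vanishes when $\deg\mu>\deg P$, and it is the ordinary coefficient of $\mu$ when $\deg\mu=\deg P$.

The $B_\mu$ need not take integer values on $S$, so we first replace them by integer polynomials.

**Lemma 5 (Rounding).** *For every monomial $\mu$ there is an integer polynomial $G_\mu=\mu+\cdots$ whose coordinates all lie in $[-1,1]$. It can be computed in polynomial time from the basis elements of degree at most $\deg\mu$.*

*Proof.* Start from $B_\mu$ and go through the monomials $\mu'$ of smaller degree, in order of decreasing degree. For each one, add $\gamma B_{\mu'}$, where $|\gamma|\le\frac12$ is chosen to make the coefficient of $\mu'$ an integer. This changes no coefficient treated earlier.

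Let $\Delta$ be a common denominator of the basis elements involved. After $j$ degrees have been treated, all denominators divide $\Delta^{j+1}$. Since $|\gamma|\le\frac12$ at each step, all numbers have polynomial size. ∎

By (2), coordinates of high degree contribute very little to the values on $S$. It remains to make the coordinates of low degree small. They are few enough that combinations of the polynomials $G_{X^i}$ suffice.

**Lemma 6 (Prescribed leading terms).** *Suppose that $S$ has a $(g,k)$-basis. Then there are integer polynomials $P_1=aX^i+\cdots$ and $P_2=bY^j+\cdots$ which vanish on $S$, with $a,b\ne0$ and $1\le i,j\le68k^2$. If $g\ge21k$, they can be computed in polynomial time from $2^g$ and the basis elements of degree at most $68k^2\max(s,t)$.*

*Proof.* By symmetry it is enough to construct $P_1$. Let $K=5k$, and let $D$ be the number of monomials of degree at most $K$. Then
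$$D\le\tfrac12(5k+1)(5k+2)\le21k^2.$$
For $c\in\mathbb Z^{3D}$ and $R\in\mathbb Z[X,Y]$ with $\deg R\le K$, put
$$
P=R+\sum_{i=1}^{3D}c_i\,G_{X^{K+i}},\qquad
\varphi(c,R)=\Big(c,\ \big(2^{4gk}[P]_\mu\big)_{\deg\mu\le K}\Big)\in\mathbb Q^{4D}.
$$
The map $\varphi$ is linear and triangular, and its image is a lattice of determinant $2^{4gkD}$. By Theorem 3, this lattice has a nonzero vector of maximum norm at most $2^{gk}$. If $g\ge21k$, then $D\le gk$, and we can compute a nonzero vector of norm at most $2^{D+gk}\le2^{2gk}$. In both cases we have $(c,R)\ne0$ with
$$
|c_i|\le2^{2gk}\ \text{ for all }i,\qquad |[P]_\mu|\le2^{-2gk}\ \text{ for }\deg\mu\le K. \tag{3}
$$

If $c$ were zero, then $P=R$ would be a nonzero integer polynomial of degree at most $K$. One of its coordinates of top degree would be a nonzero integer, contrary to (3). So $c\ne0$. If $i$ is the largest index with $c_i\ne0$, then $P=c_iX^{K+i}+\cdots$, and $K+i\le68k^2$.

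We now bound $P$ on $S$. For $\deg\mu>K$, Lemma 5 gives
$$|[P]_\mu|\le3D\cdot2^{2gk}\le2^{3gk},$$
because $63k^2\le2^{8k}\le2^{gk}$. Moreover $n+1\le2^{gn/8}$, so (2) gives
$$\sum_{\deg\mu=n}|B_\mu(z)|\le2^{gk}\,2^{-7gn/8}\qquad(z\in S).$$
Summing separately over $n\le K$ and $n>K$, we obtain
$$
|P(z)|\le2^{-2gk}\cdot2^{gk}\cdot2+2^{3gk}\cdot2^{gk}\cdot2^{-35gk/8}
=2^{1-gk}+2^{-3gk/8}<1.
$$
Since $P(z)$ is an integer, it is zero. ∎

Lemmas 2 and 6 together give the result that we will use.

**Theorem 7 (Generic method).** *A set $S$ with a $(g,k)$-basis has at most $68^2k^4$ elements. If $g\ge21k$, a set of at most $68^2k^4$ candidates containing $S$ can be computed in polynomial time from $2^g$ and the basis elements of degree at most $68k^2\max(s,t)$.*

## 4. The adaptive parabola algorithm

We now build small bases from the tangent line and an osculating parabola. In this section $s=t=1$. The function $f$ is $C^r$ with $r\in\{3,4\}$, and $f''$ has no zero on $[0,1]$. We assume that
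$$
\delta_r\le\delta\le N^{-3/5},\qquad\text{where}\quad\delta_3=N^{-5/7},\quad\delta_4=N^{-1}. \tag{4}
$$
The algorithm has an integer parameter $g\ge8$. We put
$$
\nu=\sqrt{N\delta}\ge1,\qquad E=c_02^g,\qquad Q=\lceil E\nu\rceil,\qquad k=\lceil(\log N)/g\rceil.
$$
The positive integer $c_0$ depends only on $f$ and is chosen in Lemma 10. Implied constants in Lemmas 9 to 11 depend on $f$, but not on $E$.

The algorithm moves along the curve, with a step length that depends on how close the current slope is to a fraction with small denominator.

**Algorithm 8** ($\operatorname{ListNearPoints}(N,\delta,g)$). Set $X_0:=0$. While $X_0\le N$, do the following.

1. Let $x_0=X_0/N$. Compute rationals $Y_0,\sigma,\kappa,\eta$ with $O(\log N)$ bits, within $N^{-5}$ of $Nf(x_0)$, $f'(x_0)$, $f''(x_0)/2$ and $f'''(x_0)/6$ respectively. If $r=3$, take $\eta=0$ instead.
2. Using continued fractions, find coprime integers $q,h$ with $1\le q\le Q$ and $e:=|q\sigma-h|\le1/Q$.
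3. (*Short step.*) If $e\le E\delta$, set $T:=1$. Record the candidate $(X_0,Y)$, where $Y$ is an integer nearest to $Y_0$.
4. (*Long step.*) Otherwise set $T:=\lfloor\sqrt{Ne/E}\rfloor$. Record the candidates obtained by applying Theorem 7 to the basis of Lemma 10.
5. Set $X_0:=X_0+T$.

In a long step $Ne/E>N\delta\ge1$, so $T\ge1$. For a given step, let $S'$ be the set of points of $S(N,\delta)$ with $X_0\le X<X_0+T$. In a short step, the recorded candidate is the only possible point of $S'$. For a long step, define the polynomials
$$
\xi=X-X_0,\qquad \ell=Y-Y_0-\sigma\xi,\qquad u=\xi+\beta\ell,\qquad \Gamma=u^2-\frac N\kappa\,\ell,
$$
where $\beta=\eta/(2\kappa^2)$. Note that $\sigma$, $\kappa$, $1/\kappa$, $\eta$ and $\beta$ are all $O(1)$.

**Lemma 9 (The tangent and the parabola are small).** *In a long step, the following bounds hold on $S'$:*
$$\ell=O(e/E),\qquad \Gamma=O(\nu^2),\qquad |u|\le N.$$

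*Proof.* We have $T^2\le N/Q\le N/\nu$, so $T\le(N/\delta)^{1/4}\le\sqrt N$. By (4), this implies
$$
T^r/N^{r-1}\le\delta\qquad\text{and}\qquad T^4/N^2\le N\delta. \tag{5}
$$
Taylor's formula and the first inequality give, on $S'$,
$$
\ell=\frac{\kappa\xi^2}{N}+\frac{\eta\xi^3}{N^2}+O(\delta). \tag{6}
$$
Thus $\ell=O(T^2/N+\delta)=O(e/E)$, and $u=O(\sqrt N)$. Equation (6) also gives
$$
\frac N\kappa\ell=\xi^2+\frac{\eta\xi^3}{\kappa N}+O(N\delta),\qquad
2\beta\xi\ell=\frac{\eta\xi^3}{\kappa N}+O\Big(\frac{T^4}{N^2}+T\delta\Big),\qquad
\ell^2=O\Big(\frac{T^4}{N^2}+\delta^2\Big).
$$
In $\Gamma=\xi^2+2\beta\xi\ell+\beta^2\ell^2-N\ell/\kappa$ the main terms cancel. By (5), every error term is $O(N\delta)=O(\nu^2)$. ∎

On $S'$ the polynomial $u$ can be as large as $T$. However, $\Gamma$ has the same leading form as $u^2$ and is only of size $\nu^2$. We can therefore replace all but one of the factors $u$ in a product by something much smaller, without changing the leading form.

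**Lemma 10 (A small basis for each long step).** *If $c_0$ is large enough, then after a unimodular change of coordinates the set $S'$ has a $(g,k)$-basis. The change of coordinates and the basis elements of degree at most $n$ can be computed in time polynomial in $n$, $g$ and $\log N$.*

*Proof.* Choose integers $q',h'$ with $qh'-q'h=1$. Since $e>0$, we can add a multiple of $(q,h)$ to $(q',h')$ so that $|q'\sigma-h'|\le e$. We have $q\le Q\le1/e$, and the identity
$$q'(q\sigma-h)-q(q'\sigma-h')=1$$
then gives $|q'|\le2/e$. The new coordinates are
$$X'=qY-hX,\qquad Y'=q'Y-h'X.$$

Let $\ell_1=Y-\sigma X$ and $u_1=X+\beta\ell_1$ be the linear parts of $\ell$ and $u$. Then
$$X'=(q\sigma-h)\,u_1+\big(q-\beta(q\sigma-h)\big)\,\ell_1,$$
and similarly for $Y'$. So each of $X',Y'$ has the form $\alpha u_1+\alpha'\ell_1$, with $|\alpha|\le e\le1/(E\nu)$ and $\alpha'=O(1/e)$.

By Lemma 9, there are $\lambda=O(e/E)$ and $1\le\nu_1=O(\nu)$ such that $|\ell|\le\lambda$ and $|\Gamma|\le\nu_1^2$ on $S'$. Hence $|\alpha|\nu_1+|\alpha'|\lambda=O(1/E)$. We fix $c_0$ so that this quantity is at most $2^{-g}$.

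A monomial $\mu$ of degree $n$ in $X',Y'$ is a product of $n$ such forms. Expanding the product gives
$$
\mu=\sum_{a+b=n}\gamma_{ab}\,u_1^a\ell_1^b,\qquad \sum_{a+b=n}|\gamma_{ab}|\,\nu_1^a\lambda^b\le2^{-gn}.
$$
Define
$$
B_\mu=\sum_{a+b=n}\gamma_{ab}\,u^{a\bmod2}\,\Gamma^{\lfloor a/2\rfloor}\,\ell^b.
$$
The leading forms of $u$, $\Gamma$ and $\ell$ are $u_1$, $u_1^2$ and $\ell_1$, so $B_\mu=\mu+\cdots$. On $S'$ we have $|u|\le N\nu_1$, and therefore
$$|B_\mu|\le N2^{-gn}\le2^{g(k-n)}.$$
All these formulas involve rationals with $O(g+\log N)$ bits, which gives the complexity claim. ∎

Steps are shorter near fractions with small denominators. The next lemma shows that this does not affect the order of their total number.

**Lemma 11 (Number of steps).** *Algorithm 8 makes $O(E^2N^{3/4}\delta^{1/4})$ steps.*

*Proof.* Fix a pair $(q,h)$ and a number $e_0\ge E\delta$. If a step uses $(q,h)$ and has $e\le e_0$, then
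$$|qf'(X_0/N)-h|\le e_0+qN^{-5}\le2e_0.$$
Since $|f''|$ is bounded below, the starting points of these steps lie in an interval of length $O(Ne_0/q)$.

Taking $e_0=E\delta$ shows that $(q,h)$ is used in $O(1+NE\delta/q)$ short steps.

A long step with $e_0/2<e\le e_0$ has length at least $\frac12\sqrt{Ne_0/(2E)}$. So $(q,h)$ is used in $O(1+\sqrt{NEe_0}/q)$ such steps. We sum this over the $O(\log N)$ values $e_0=2^{-j}/Q$, $j\ge0$, which exceed $E\delta$. It follows that $(q,h)$ is used in $O(\log N+\sqrt{NE/Q}/q)$ long steps.

For each $q\le Q$ there are $O(q)$ possible values of $h$. As $Q\le2E\nu$, the total number of steps is
$$
O\big(Q^2\log N+NE\delta Q+\sqrt{NEQ}\big)=O\big(E^2(\nu^2\log N+\nu^3+\sqrt{N\nu})\big).
$$
By (4) we have $1\le\nu\le N^{1/5}$. The last term therefore dominates, and $\sqrt{N\nu}=N^{3/4}\delta^{1/4}$. ∎

**Theorem 12 (Complexity and correctness of $\operatorname{ListNearPoints}$).** *Let $f\in C^r([0,1])$ with $r\in\{3,4\}$, suppose that $f''$ has no zero, and let $\delta$ satisfy (4). Then*
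$$\#S(N,\delta)=O\big(N^{3/4}\delta^{1/4}\log^4N\big).$$
*If $f$ is polynomial-time computable, then $S(N,\delta)$ can be listed in deterministic time*
$$N^{3/4}\delta^{1/4}\,2^{O(\sqrt{\log N})}.$$
*The factor $N^{3/4}\delta^{1/4}$ equals $N^{1/2}$ at $\delta=\delta_4$ and $N^{4/7}$ at $\delta=\delta_3$.*

*Proof.* The sets $S'$ partition $S(N,\delta)$. For the count, take $g=8$ and use only this partition. By Lemma 11 it has $O(N^{3/4}\delta^{1/4})$ parts. By Lemma 10 and the first half of Theorem 7, each part has $O(\log^4N)$ points.

For the algorithm, take $g=\lceil21\sqrt{\log N}\rceil$. Then $21k\le\sqrt{\log N}+21\le g$, so the second half of Theorem 7 applies, and the recorded candidates contain $S(N,\delta)$. Each step needs basis elements of degree at most $68k^2=O(\log N)$, and thus takes time polynomial in $\log N$. Finally $E^2=2^{O(\sqrt{\log N})}$, and Lemma 11 gives the bound. ∎

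Since $S(N,0)\subset S(N,\delta_r)$, the two counting bounds stated in the abstract follow.

## 5. The high-order algorithm

When $\delta$ is much smaller than $1/N$, longer steps become possible if the parabola is replaced by curves of higher degree. We also allow the two variables to have different precisions. For an interval $J\subset[0,1]$ and positive integers $U,V$, let
$$
S_J(U,V,\omega)=\{(X,Y)\in\mathbb Z^2:\ X/U\in J,\ |Y/V-f(X/U)|\le\omega\}.
$$
Listing this set has the same meaning as before.

In this section the weights $s,t$ are arbitrary, and $\deg x=s$, $\deg y=t$. The function $f$ is real on $[0,1]$ and holomorphic on a connected neighbourhood of it. It is also transcendental, meaning that $P(x,f(x))\not\equiv0$ for every nonzero $P\in\mathbb C[x,y]$.

We treat the base point $c$ of a step as a variable. Let $\mathbb K$ be the algebraic closure of the field of meromorphic functions of $c$ on this neighbourhood. The derivation $\partial_c$ extends to $\mathbb K$, and its field of constants is $\mathbb C$. The substitution
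$$
x=c+\tau,\qquad y=\sum_{i\ge0}\frac{f^{(i)}(c)}{i!}\,\tau^i+w
$$
embeds $\mathbb K[x,y]$ in $\mathbb K[[\tau,w]]$, which is its completion at the point $(c,f(c))$. Let $v(P)$ be the least value of $i+st\,j$ over the monomials $\tau^iw^j$ which occur in the image of $P$. Then $v$ is a valuation. It measures how small $P$ is on the region $|\tau|\le\rho$, $|w|\le\rho^{st}$ as $\rho\to0$.

**Lemma 13 (Relationship between order and degree).** *Every nonzero $P\in\mathbb K[x,y]$ satisfies $v(P)\le\deg P$.*

*Proof.* We first claim that nonzero coprime polynomials $P_1,P_2$ satisfy
$$
\frac{v(P_1)v(P_2)}{st}\le\dim\frac{\mathbb K[[\tau,w]]}{(P_1,P_2)}\le\dim\frac{\mathbb K[x,y]}{(P_1,P_2)}\le\frac{\deg P_1\deg P_2}{st}. \tag{7}
$$
The middle inequality compares one intersection multiplicity with the sum of all of them. For the first, substitute $w=w_1^{st}$. This multiplies the dimension by $st$ and turns $v$ into the ordinary order, and an intersection multiplicity is at least the product of the orders. For the last, substitute $x=x_1^s$ and $y=y_1^t$. This multiplies the dimension by $st$ and turns $\deg$ into the ordinary degree, so Bézout's theorem applies.

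Both $v$ and $\deg$ are additive on products, so we may assume that $P$ is irreducible, of degree $n\ge1$. Scale $P$ so that one of its coefficients is $1$, and let $\dot P$ be obtained by applying $\partial_c$ to its coefficients.

If $\dot P=0$, then $P\in\mathbb C[x,y]$. Since $f$ is transcendental, $P(c,f(c))\ne0$, and so $v(P)=0$.

Otherwise $\dot P$ is nonzero, has degree at most $n$, and lacks a monomial which occurs in $P$. It is therefore coprime to $P$. Its image in $\mathbb K[[\tau,w]]$ is obtained from that of $P$ by applying $\partial_c-\partial_\tau$, because this derivation kills $x$ and $y$. Hence $v(\dot P)\ge v(P)-1$, and (7) gives
$$v(P)\,(v(P)-1)\le n^2.$$
As $v(P)$ and $n$ are integers, $v(P)\le n$. ∎

We now show that this bound is almost attained by polynomials with prescribed leading terms.

**Lemma 14 (High-order polynomials with prescribed leading terms).** *Let $0<\theta<1$. There are a positive multiple $d$ of $st$ and polynomials*
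$$A_1=x^{d/s}+\cdots,\qquad A_2=y^{d/t}+\cdots$$
*with $v(A_1),v(A_2)\ge\theta d$, whose coefficients lie in $\mathbb Q(c,f(c),f'(c),\dots)$.*

*Proof.* Consider the vector space
$$W_n=\{P\in\mathbb K[x,y]:\ \deg P\le n,\ v(P)\ge n-st-2\}.$$
Comparing lattice points with areas of triangles, we see that there are at least $n^2/(2st)$ monomials of degree at most $n$. Likewise, at most $(n-1)^2/(2st)$ linear conditions are imposed on their coefficients. So $\dim W_n\to\infty$.

Let $R$ be the greatest common divisor of the elements of $W_n$. Write $W_n=R\,W'$ and $n'=n-\deg R$. By Lemma 13 applied to $R$, every $P\in W'$ satisfies
$$\deg P\le n',\qquad v(P)\ge n'-st-2.$$
Since $\dim W'=\dim W_n$, we have $n'\to\infty$. Fix $n$ so large that $n'-st-2>\theta n'$.

Choose a nonzero $P_1\in W'$. For each irreducible factor of $P_1$, its multiples in $W'$ form a proper subspace. As $\mathbb K$ is infinite, some $P_2\in W'$ is coprime to $P_1$.

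The quotient $\mathbb K[x,y]/(P_1,P_2)$ has finite dimension, so it is spanned by the polynomials of degree at most some $n_1$. Thus every polynomial can be written $F_0+F_1P_1+F_2P_2$ with $\deg F_0\le n_1$. By induction on $j$, every polynomial is congruent modulo $(P_1,P_2)^j$ to one of degree at most $n_1+jn'$.

Let $d$ be a large multiple of $st$, and let $j=\lfloor(d-1-n_1)/n'\rfloor$. Applying the last statement to $x^{d/s}$ and $y^{d/t}$ gives $A_1,A_2\in(P_1,P_2)^j$ with the required leading terms. Their order is at least $j(n'-st-2)$, which exceeds $\theta d$ for large $d$.

Finally, the conditions $v(A_i)\ge\theta d$ form a linear system for the lower coefficients of $A_i$, with entries in $\mathbb Q(c,f,f',\dots)$. The system is solvable over $\mathbb K$, hence over this subfield. ∎

**Theorem 15 (Complexity for thin neighbourhoods).** *Let $f$ be as above and polynomial-time computable. Fix positive integers $s,t$ and $\varepsilon>0$. There is a finite set $\Sigma\subset[0,1]$ with the following property. For every fixed closed interval $J\subset[0,1]\setminus\Sigma$ with rational endpoints, the set $S_J(U,V,\omega)$ can be listed in deterministic time $O(H^{1+\varepsilon})$, where*
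$$H=\max(U^{1/s},V^{1/t})$$
*and $\omega\le H^{-st}$ is a positive rational with $O(\log H)$ bits.*

*One can take $\Sigma=\emptyset$ if $f(x)=a\,b^x$ or $f(x)=a\log(x+b)$, with polynomial-time computable constants $a,b$.*

Taking $s=t$, $U=V=N$ and $\omega=N^{-s}$ gives the last item of Section 1.3.

*Proof.* Fix a small rational $\varepsilon'>0$, and apply Lemma 14 with $\theta=(1+2\varepsilon')/(1+3\varepsilon')$. The coefficients of $A_1$ and $A_2$ have a common denominator in $\mathbb Q[c,f,f',\dots]$, which is a nonzero analytic function of $c$. Let $\Sigma$ be the set of its zeros in $[0,1]$.

For $c\in J$, write $A_{i,c}$ for the real polynomial obtained by evaluating the coefficients of $A_i$ at $c$. These coefficients are bounded and polynomial-time computable on $J$. By Taylor's formula, uniformly for $c\in J$ and small $\rho$,
$$
A_{i,c}(x,y)=O(\rho^{\theta d})\qquad\text{whenever }|x-c|\le\rho,\quad|y-f(x)|\le\rho^{st}. \tag{8}
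$$

Let $\rho$ be a power of $2$ within a factor $2$ of $H^{-1-3\varepsilon'}$. Cover the region $x\in J$, $|y-f(x)|\le\omega$ by boxes
$$|x-c|\le\rho,\qquad |y-f(x)-w_0|\le\rho^{st},$$
where $c\in J$ and $w_0$ are rationals with $O(\log H)$ bits. This takes $O(H^{1+3\varepsilon'(1+st)})$ boxes. For each box, put
$$
\tilde A_1=U^{d/s}A_{1,c}\Big(\frac XU,\frac YV-w_0\Big),\qquad
\tilde A_2=V^{d/t}A_{2,c}\Big(\frac XU,\frac YV-w_0\Big).
$$
Then $\tilde A_1=X^{d/s}+\cdots$ and $\tilde A_2=Y^{d/t}+\cdots$. By (8), both are $O(H^d\rho^{\theta d})=O(H^{-2\varepsilon'd})$ when $(X/U,Y/V)$ lies in the box.

On the box, a monomial $\mu$ of bounded degree is $O(H^{\deg\mu})$. So for large $H$ we can round the lower coefficients to rationals with $O(\log H)$ bits and still have
$$|\tilde A_1|,|\tilde A_2|\le2^{-gd},\qquad g=\lfloor\varepsilon'\log H\rfloor.$$

Every monomial can be written uniquely as $\mu=X^{i+n_1d/s}\,Y^{j+n_2d/t}$ with $0\le i<d/s$ and $0\le j<d/t$. Put
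$$B_\mu=X^iY^j\tilde A_1^{\,n_1}\tilde A_2^{\,n_2}=\mu+\cdots.$$
Since $d(n_1+n_2)>\deg\mu-2d$, on the box we have
$$|B_\mu|=O(H^{2d})\cdot2^{g(2d-\deg\mu)}.$$
For large $H$ this is a $(g,k)$-basis for the integer points of the box, with the constant $k=\lceil2d+3d/\varepsilon'\rceil$, and $g\ge21k$. By Theorem 7, each box costs time polynomial in $\log H$. Choosing $3\varepsilon'(1+st)<\varepsilon$ proves the first claim.

For the second claim, fix a rational $c_*\in[0,1]\setminus\Sigma$. For $c\in[0,1]$ consider, in the two cases respectively, the maps
$$
\Phi_c(x,y)=(x+c_*-c,\ b^{c_*-c}y),\qquad
\Phi_c(x,y)=(\lambda(x+b)-b,\ y+a\log\lambda),
$$
where $\lambda=(c_*+b)/(c+b)$. Each map sends the graph of $f$ near $c$ to the graph near $c_*$, and it multiplies $\tau$ and $w$ by nonzero constants. It also acts on $x$ and $y$ separately by affine maps. After division by its leading coefficient, $A_{i,c_*}\circ\Phi_c$ therefore has the required leading term and satisfies (8). Its coefficients are bounded and polynomial-time computable on all of $[0,1]$, so we can use it in place of $A_{i,c}$. ∎

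## 6. Conclusion and future work

We have shown that the hard-to-round cases of a smooth function with nonvanishing second derivative can be found in time $2^{p/2+O(\sqrt p)}$, with no unproved assumption. The same method treats thinner neighbourhoods of transcendental curves and gives new bounds for the number of integer points on $C^3$ and $C^4$ arcs.

Several questions remain. We made no attempt to reduce the constants, and we do not claim that these algorithms compete with [2] at the precisions used in practice. Theorem 15 reaches the heuristic exponent $p^2/(p+m)$ only when $m/p$ is an integer, because Lemma 13 relies on integrality. For $C^3$ arcs there is still a gap between $4/7$ and the expected exponent $1/2$. Finally, for a particular function such as the exponential, the set $S(2^p,2^{-p})$ is expected to be very small, and we do not know whether it can be listed with an exponent below $1/2$.
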